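# Generic failure of the Riemann hypothesis for the semiclassical zeta function of a negatively curved surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** The semiclassical (Gutzwiller–Voros) zeta function extends Selberg's zeta function to closed surfaces of variable negative curvature. Infinitely many of its zeros are known to approach the imaginary axis. We prove that for a generic metric only finitely many zeros lie on this axis, and only finitely many are paired by $s\mapsto -s$. Thus neither the Riemann hypothesis nor the functional equation of Selberg's theory persists in variable curvature. More precisely, the high zeros near the axis move independently under conformal perturbations. They are algebraically independent over the field generated by the Laplace eigenvalues and the lengths of closed geodesics.

## 1 Introduction

### 1.1 General context

Selberg [Se] attached a zeta function to the closed geodesics of a compact hyperbolic surface. Its non-trivial zeros are given by the eigenvalues of the Laplacian. All but finitely many therefore lie on one vertical line, which is the **Riemann hypothesis** for this function. They are also exchanged by a **functional equation**. Smale [Sm] asked how much of this theory extends to other hyperbolic flows. Meromorphic continuation does [GLP, DZ], but much less is known about the zeros.

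In variable negative curvature the natural candidate is the **semiclassical zeta function** of Gutzwiller and Voros [Gu, Vo]. Physicists use its zeros as approximate energy levels of a chaotic system. Faure and Tsujii [FT] proved that its zeros concentrate along the imaginary axis. They suggested that it is the right function for extending Selberg's two properties.

We show that on a generic surface **both properties fail, at every zero near the axis with finitely many exceptions**.

#### Related papers

- The closest result is the asymptotic Riemann hypothesis of [FT], recalled in Theorem 1.1. It does not decide whether the zeros lie on the axis. The link with wave dynamics is pursued in [Fa]. To our knowledge, no negatively curved surface was known to have infinitely many zeros near the axis but off it.
- In physics, Berry and Keating [BK] build the functional equation of the quantum determinant into a resummation of the zeta function. They do not derive it from the product over closed orbits.
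- Humbert [Hu] uses the line along which Ruelle resonances concentrate to prove local length spectrum rigidity of hyperbolic surfaces. For the semiclassical zeta function this line is the same for all metrics, so we have to study individual zeros.
- Perturbations of resonances are studied in [GB], at $s=0$ in [CDDP], and for generic expanding maps in [Je].
- In constant curvature, Anantharaman and Zelditch [AZ] identify residues of weighted zeta functions with products of boundary distributions. A product structure for subshifts appears in [Ha2], and horocyclic invariance in variable curvature in [FG]. Proposition 3.2 is a version of this idea.

### 1.2 The zeta function and the question

**Metrics.** Let $M$ be a closed oriented surface of genus at least $2$. Let $\mathcal M$ be the space of $C^\infty$ metrics of negative curvature on $M$, with the $C^\infty$ topology. All statements and proofs also hold if $\mathcal M$ is restricted to one conformal class.

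**Zeta function.** For $g\in\mathcal M$, let $\mathcal P$ be the set of primitive oriented closed geodesics. Write $\ell_\gamma$ for the length of $\gamma$ and $\Lambda_\gamma>1$ for the expanding eigenvalue of its linearized Poincaré map. For $\operatorname{Re}s$ large,

$$
Z_g(s)=\exp\Big(-\sum_{\gamma\in\mathcal P}\sum_{m\ge1}\frac1m\,\frac{e^{-sm\ell_\gamma}}{\Lambda_\gamma^{m/2}-\Lambda_\gamma^{-m/2}}\Big)=\prod_{\gamma\in\mathcal P}\prod_{k\ge0}\big(1-\Lambda_\gamma^{-\frac12-k}e^{-s\ell_\gamma}\big).\tag{1.1}
$$

In curvature $-1$ this is Selberg's function evaluated at $s+\frac12$. Its non-trivial zeros then solve $s^2+\lambda_j=\frac14$, where the $\lambda_j$ are the Laplace eigenvalues.

**Theorem 1.1** ([FT, Theorem 1.2]). *The function $Z_g$ is meromorphic on $\mathbb C$. There is $\chi_0>0$ such that, for every small $\tau>0$, all but finitely many zeros satisfy $|\operatorname{Re}s|<\tau$ or $\operatorname{Re}s<-\chi_0+\tau$. For large $T$, the number of zeros with $|\operatorname{Re}s|<\tau$ and $|\operatorname{Im}s|\le T$ is comparable to $T^2$.*

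**Problem 1.2.** Up to finitely many exceptions, do the zeros near the imaginary axis lie on it? Are they at least symmetric under $s\mapsto-s$?

### 1.3 Main result: the zeros avoid the critical line

**Theorem 1.3 (Failure of the Riemann hypothesis).** *There is a residual set $\mathcal M_0\subset\mathcal M$ such that, for $g\in\mathcal M_0$, the functions $Z_g(s)$ and $Z_g(-s)$ have only finitely many common zeros. In particular, $Z_g$ has only finitely many zeros on the imaginary axis.*

The proof is in Section 7.

**Remark 1.4.**

- For $g\in\mathcal M_0$, no self-adjoint operator has the numbers $-s^2$ as its eigenvalues, where $s$ runs over the high zeros near the axis. There is also no identity $Z_g(-s)=E(s)Z_g(s)$ in which $E$ has finitely many zeros and poles in a strip around the axis.
- The set $\mathcal M_0$ is dense, so it contains metrics arbitrarily close to any hyperbolic metric.
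- We do not prove that the conclusion holds for every metric of non-constant curvature. Nor do we determine on which side of the axis the zeros lie.

### 1.4 Sketch of proof

We compute how a zero $s$ moves when $g$ is replaced by $e^{2\varepsilon f}g$.

1. The derivative $ds(f)$ is the residue of a weighted sum over closed geodesics. This residue is a functional on the space of geodesics, that is, on pairs of boundary points. After a change of weight, it is invariant under the fundamental group acting on **each boundary point separately**.
2. If $|\operatorname{Im}s|$ is large, such a functional contains **frequencies of both signs** in each variable. The reason is that the contact structure shifts frequencies under holonomy. This is needed because functions on $M$ see only two of the four frequency quadrants.
3. We take bounded functions $f_n$ that oscillate at scale $\Lambda_\gamma^{-n}$ across a closed geodesic $\gamma$. Steps 1 and 2 give
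$$ds(f_n)\sim C\,\Lambda_\gamma^{\,n}e^{-2ns\ell_\gamma},\qquad C\ne0 .$$
4. The phase of this expression turns with $n$, at a rate that determines $s$ modulo a lattice. For a generic metric, a zero therefore cannot be confined to a line, and different zeros cannot move together.

### 1.5 Further results

Theorem 1.3 follows from two stronger statements. For $\tau,\omega_0>0$ put
$$\mathcal B=\{s:\ |\operatorname{Re}s|<\tau,\ |\operatorname{Im}s|>\omega_0\}.$$

**Theorem 1.5 (Independent motion of the zeros).** *For $g\in\mathcal M_0$ there are $\tau,\omega_0>0$ with the following properties. Each zero $s\in\mathcal B$ persists without splitting for nearby metrics, and has a derivative $ds(f)$ along $e^{2\varepsilon f}g$. If $s_1,\dots,s_k\in\mathcal B$ are distinct zeros, $c_j\in\mathbb C$, and for some constant $C$*

$$
\Big|\sum_jc_j\,ds_j(f)\Big|\le C\sup|f|\qquad\text{for all }f\in C^\infty(M),\tag{1.2}
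$$

*then all $c_j$ vanish. In particular, if all $\operatorname{Im}s_j>0$, the map $f\mapsto(ds_j(f))_j$ sends $C^\infty(M;\mathbb R)$ onto $\mathbb C^k$.*

**Theorem 1.6 (Algebraic independence).** *For $g\in\mathcal M_0$, the distinct zeros of $Z_g$ in $\mathcal B$ are algebraically independent over the field generated by all lengths $\ell_\gamma$ and all Laplace eigenvalues $\lambda_j$.*

Here $s$ and $\bar s$ count as different zeros. Hence no vertical line contains more than one conjugate pair of zeros in $\mathcal B$, and no algebraic relation replaces $s^2+\lambda_j=\frac14$.

### 1.6 Organization of the paper

**First part: an arbitrary fixed metric.** Section 2 collects the geometry. Sections 3, 4 and 5 carry out steps 1, 2 and 3 above.

**Second part: generic metrics.** Section 6 defines $\mathcal M_0$ and proves Theorem 1.5. Section 7 deduces Theorems 1.6 and 1.3.

**Appendices.** Appendix A continues the weighted sums meromorphically. Appendix B treats differentiability with respect to the metric.

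## 2 The space of geodesics of a negatively curved surface

In Sections 2 to 5 the metric $g\in\mathcal M$ is fixed and $Z=Z_g$. The letters $C,c$ denote positive constants that may change from line to line.

### 2.1 The flow and the boundary circle

Let $X$ generate the geodesic flow $\phi^t$ on $SM$, and let $K$ be the curvature. The slopes $r^u>0>r^s$ of the unstable and stable Jacobi fields solve $Xr+r^2+K=0$. With $a_2=(r^u-r^s)^{-1}$ we have

$$
X\log a_2=r^u+r^s,\qquad \log\Lambda_\gamma=\int_\gamma r^u.\tag{2.1}
$$

The pressure of $-r^u$ is zero [BR]. By Hurder and Katok [HK], the stable and unstable bundles, and hence $r^u,r^s$, are $C^{1+\beta}$ for every $\beta<1$. We fix $\beta=3/4$.

Let $\Gamma=\pi_1(M)$ act on the universal cover $\tilde M$. Parametrize the boundary circle $\partial$ by the visual angle from a point $o$. Let $\mathcal G$ be the smooth surface of oriented geodesics, so that $S\tilde M=\mathcal G\times\mathbb R_t$. We use the following standard facts, in which the regularity comes from [HK].

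- The forward and backward endpoints $(\xi,\eta)$ give a $C^{1+\beta}$ diffeomorphism from $\mathcal G$ onto the complement of the diagonal in $\partial\times\partial$. The Liouville area form is $\Omega(\xi,\eta)\,d\xi\,d\eta$, with $\Omega$ positive, symmetric and locally $C^\beta$.
- The group $\Gamma$ acts on $\partial$ by $C^{1+\beta}$ diffeomorphisms, with dense orbits. It acts cocompactly on triples of distinct points.
- Twice the Gromov product, $\Phi(\xi,\eta)=2(\xi|\eta)_o$, is locally $C^{1+\beta}$ and tends to $+\infty$ at the diagonal. The Busemann cocycle $B(h,\xi)=\lim_{p\to\xi}\big(d(h^{-1}o,p)-d(o,p)\big)$ is $C^{1+\beta}$ in $\xi$.

For $h\in\Gamma$,

$$
\Omega(h\xi,h\eta)\,h'(\xi)h'(\eta)=\Omega(\xi,\eta),\qquad \Phi(h\xi,h\eta)=\Phi(\xi,\eta)+B(h,\xi)+B(h,\eta).\tag{2.2}
$$

Each $\gamma\in\Gamma\setminus\{e\}$ has a length $\ell_\gamma$, a multiplier $\Lambda_\gamma$ and fixed points $\gamma^\pm$. They satisfy $\gamma'(\gamma^\pm)=\Lambda_\gamma^{\mp1}$ and $B(\gamma,\gamma^\pm)=\pm\ell_\gamma$. By (2.2), the coordinate

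$$
x_\gamma(\xi)=\int_{\gamma^+}^{\xi}\Omega(\xi',\gamma^-)\,d\xi'\qquad\text{satisfies}\qquad x_\gamma\circ\gamma=\Lambda_\gamma^{-1}x_\gamma.\tag{2.3}
$$

It is therefore a diffeomorphism from $\partial\setminus\{\gamma^-\}$ onto $\mathbb R$.

For a rectangle $R=[\xi,\xi']\times[\eta,\eta']$ write
$$\square_RH=H(\xi,\eta)-H(\xi',\eta)-H(\xi,\eta')+H(\xi',\eta').$$
The contact property of the flow takes the form [Ot]

$$
|\square_R\Phi|=\int_R\Omega\,d\xi\,d\eta\qquad(R\subset\mathcal G).\tag{2.4}
$$

### 2.2 Functions that are Hölder in each variable

**Definition 2.1.** For $0<a<1$, let $C^{a,a}$ be the space of $a$-Hölder functions $H(\xi,\eta)$ with $|\square_RH|\le C|\xi-\xi'|^a|\eta-\eta'|^a$, with its natural norm. A function on $\mathcal G\times\mathbb R$ is **$a$-regular** if it is $C^\infty$ in $t$ with values in $C^{a,a}_{\rm loc}(\mathcal G)$.

The space $C^{a,a}$ is an algebra. It is preserved by bi-Lipschitz changes of each variable and by composition with smooth functions. For $a\le\beta$ it contains the $C^{3/2}$ functions, and the products $\varphi_1(\xi)\varphi_2(\eta)$ with $\varphi_i\in C^\beta$. By interpolation, a uniformly convergent sequence that is bounded in $C^{a,a}$ converges in $C^{a',a'}$ for every $a'<a$. The Riccati equation shows that $r^u$ and $r^s$ are $\beta$-regular.

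**Lemma 2.2.** *We have $\log\Omega\in C^{\beta,\beta}_{\rm loc}(\mathcal G)$.*

*Proof.* By (2.2), $\square_R\log\Omega$ is unchanged when $R$ is replaced by $hR$. Let $R$ be a small rectangle in a fixed compact subset of $\mathcal G$. Choose $h\in\Gamma$ sending $(\xi,\eta,\eta')$ into a fixed compact set of distinct triples. The arc $h[\eta,\eta']$ then has length at least $c$, and lies at distance at least $c$ from $h\xi$.

Since $hR$ has the same small area as $R$, we get $|h\xi-h\xi'|\le C\operatorname{area}(R)$. As $\log\Omega$ is locally $C^\beta$, it follows that $|\square_{hR}\log\Omega|\le C\operatorname{area}(R)^\beta$. ∎

### 2.3 Variation of lengths and multipliers

Write $\Delta=\operatorname{div}\operatorname{grad}$ and $X_\perp f(v)=df(v^\perp)$. A dot denotes the derivative at $\varepsilon=0$ along $e^{2\varepsilon f}g$.

**Lemma 2.3.** *For every closed geodesic,*

$$
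\dot\ell_\gamma=\int_\gamma f,\qquad \frac{\dot\Lambda_\gamma}{\Lambda_\gamma}=\int_\gamma\mathcal Df,\qquad \mathcal Df=a_2\Delta f+a_1X_\perp f+a_0f.\tag{2.5}
$$

*The coefficients $a_i$ are $\alpha_1$-regular for some $\alpha_1\in(\frac12,\frac23]$, and $\mathcal Df(-v)=\mathcal Df(v)$.*

*Proof.* The first formula is the first variation of length. The normal displacement $y$ of the geodesic solves $y''+Ky=X_\perp f$. Along the displaced geodesic, the curvature and the Riccati equation vary as follows:
$$\dot K=-2Kf-\Delta f+yX_\perp K,\qquad (\dot r^u)'+2r^u\dot r^u=fXr^u-\dot K .$$
By (2.1), $-Xa_2+2r^ua_2=1$. Integrating by parts gives
$$\frac{\dot\Lambda_\gamma}{\Lambda_\gamma}=\int_\gamma(\dot r^u+fr^u)=\int_\gamma\big(a_2\Delta f+a_0f-ky\big),$$
where $a_0=a_2(K-r^ur^s)$ and $k=a_2X_\perp K$. Put $a_1=a_2(b_++b_-)$, with
$$b_+=\int_0^\infty e^{\int_0^tr^s\circ\phi^{t'}dt'}\,k\circ\phi^t\,dt,\qquad b_-=\int_{-\infty}^0e^{\int_0^tr^u\circ\phi^{t'}dt'}\,k\circ\phi^t\,dt .$$
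Then $Xb_+=-r^sb_+-k$ and $Xb_-=-r^ub_-+k$, whence $(X^2+K)a_1=-k$. Two more integrations by parts give (2.5). The symmetry follows from $r^u(-v)=-r^s(v)$.

The functions $a_2,a_0,k$ are $\beta$-regular, so it remains to treat $b_\pm$. Let $F_t$ be the integrand of $b_+$. By (2.1), its exponential factor is comparable to $\|d\phi^t\|^{-1}$. The vector $\partial_\eta$ is tangent to the weak stable leaves. Hence, on compact sets,
$$|F_t|+|\partial_\eta F_t|\le Ce^{-ct},\qquad|\partial_\xi F_t|\le C,\qquad\|F_t\|_{C^{3/2}}\le Ce^{Ct}.$$
On a rectangle with sides $\delta_1,\delta_2$, these give
$$|\square_RF_t|\le C\min\big(e^{-ct/2}(\delta_1\delta_2)^{1/2},\ e^{Ct}(\delta_1\delta_2)^{3/4}\big).$$
For $\alpha_1>\frac12$ close to $\frac12$, the $C^{\alpha_1,\alpha_1}$ norm of $F_t$ therefore decays exponentially. The equation for $Xb_+$ then controls all derivatives along the flow. The function $b_-$ is treated symmetrically. ∎

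**Choice of constants.** Fix $\alpha\in(\frac12,\alpha_1)$. Let $\mathcal A$ be the closure of $C^{\alpha_1,\alpha_1}$ in $C^{\alpha,\alpha}(\partial\times\partial)$. Fejér means show that sums of products of smooth functions are dense in $\mathcal A$. Let $\mathcal A_c$ consist of the elements supported off the diagonal.

Fix $\tau>0$ with $\tau<(\alpha-\frac12)\min r^u$. It will be decreased once, in Lemma 4.2. Put $w_s(\gamma)=\Lambda_\gamma^{-1/2}e^{-s\ell_\gamma}$. Then

$$
\Lambda_\gamma^{-1}<|w_s(\gamma)|<1\qquad\text{for }|\operatorname{Re}s|<\tau.\tag{2.6}
$$

Since $-r^u$ has zero pressure, the following sum over conjugacy classes converges:

$$
\sum_{[\gamma]}\ell_\gamma\,\Lambda_\gamma^{-\frac12-\alpha}e^{\tau\ell_\gamma}<\infty.\tag{2.7}
$$

## 3 Weighted sums over closed geodesics and their polar parts

### 3.1 Continuation

For $H\in\mathcal A_c$ and $\operatorname{Re}s$ large, define
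$$\Xi_s(H)=\sum_{\gamma\in\Gamma\setminus\{e\}}w_s(\gamma)\,H(\gamma^+,\gamma^-).$$
For a compactly supported function $F$ on $S\tilde M$, put $\mathcal IF=\int_{\mathbb R}F\,dt$ and $\overline F=\sum_{h\in\Gamma}F\circ h$. Here the bar denotes periodization. Unfolding gives

$$
\Xi_s(\mathcal IF)=\sum_{\gamma\in\mathcal P}\sum_{m\ge1}w_s(\gamma)^m\int_\gamma\overline F.\tag{3.1}
$$

**Proposition 3.1.** *The functions $Z(s)$ and $Z(s)\Xi_s(H)$ are holomorphic on $\operatorname{Re}s>-\tau$. For $H$ supported in a fixed compact subset of $\mathcal G$, we have $|Z(s)\Xi_s(H)|\le C\|H\|_{\mathcal A}$ locally uniformly in $s$.*

The proof is in Appendix A.

We now differentiate the product (1.1). By (2.7), the factors with $k\ge1$ contribute functions that are holomorphic on $\operatorname{Re}s>-\tau$. For $f\in C_c^\infty(\tilde M)$ and the variation $e^{2\varepsilon\overline f}g$, we obtain

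$$
\frac{\dot Z}{Z}(s)\underset{(2.5),(3.1)}{=}\Xi_s\Big(\mathcal I\big(sf+\tfrac12\mathcal Df\big)\Big)+\text{holomorphic}.\tag{3.2}
$$

In the same way, $Z'/Z-\Xi_s(\mathcal If)$ is holomorphic when $\overline f=1$. So every zero $s_0$ of $Z$ with $|\operatorname{Re}s_0|<\tau$ is a pole of some $\Xi_s(H)$.

Let $\nu\ge1$ be the largest order of this pole as $H$ varies. It is finite by Proposition 3.1. Define the **leading polar part**
$$\mathcal T(H)=\lim_{s\to s_0}(s-s_0)^\nu\,\Xi_s(H).$$
This is a non-zero continuous functional on $\mathcal A_c$. The substitution $\gamma\mapsto\gamma^{-1}$ shows that it is symmetric in $\xi$ and $\eta$.

### 3.2 Invariance in each variable

Put
$$j_s(h,\xi)=h'(\xi)^{1/2}e^{-sB(h,\xi)},\qquad \mathcal K_s=\Omega^{1/2}e^{s\Phi}.$$
By Lemma 2.2, $\mathcal K_s^{\pm1}\in C_{\rm loc}^{\beta,\beta}$. By (2.2),

$$
\mathcal K_s(h\xi,h\eta)\,j_s(h,\xi)\,j_s(h,\eta)=\mathcal K_s(\xi,\eta),\qquad j_s(\gamma,\gamma^\pm)=w_s(\gamma)^{\pm1}.\tag{3.3}
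$$

The group $\Gamma$ acts on functions on $\partial$ by $\varphi|h=j_s(h,\cdot)\,\varphi\circ h$. Thus $\Gamma\times\Gamma$ acts on $\mathcal A$.

**Proposition 3.2.** *The functional $G(H)=\mathcal T(H/\mathcal K_{s_0})$ extends to a non-zero continuous functional on $\mathcal A$. This extension is invariant under $\Gamma\times\Gamma$, acting with parameter $s_0$.*

*Proof.* Invariance under $(h,h)$ follows from (3.3) and the substitution $\gamma\mapsto h\gamma h^{-1}$.

Now suppose that both $H$ and $H_1=H|(h,e)$ lie in $\mathcal A_c$. We compare the term $h\gamma$ of $\Xi_s(H/\mathcal K_s)$ with the term $\gamma$ of $\Xi_s(H_1/\mathcal K_s)$.

Assume first that $(\gamma^+,\gamma^-)$ and $(h\gamma^+,\gamma^-)$ lie in a fixed compact subset of $\mathcal G$. By (2.3), $\gamma^{\pm1}$ sends the complement of a fixed small neighbourhood of $\gamma^\mp$ to within $O(\Lambda_\gamma^{-1})$ of $\gamma^\pm$. With finitely many exceptions, the fixed points of $h\gamma$ therefore satisfy

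$$
\xi_1:=(h\gamma)^+=h\gamma^++O(\Lambda_\gamma^{-1}),\qquad \eta_1:=(h\gamma)^-=\gamma^-+O(\Lambda_\gamma^{-1}).\tag{3.4}
$$

The assumption holds whenever the term $\gamma$ is non-zero. It also holds, with finitely many exceptions, whenever the term $h\gamma$ is non-zero: apply (3.4) to $h^{-1}$ and $h\gamma$.

The cocycle identity and (3.3) give
$$w_s(h\gamma)=j_s(h,\gamma\xi_1)\,j_s(\gamma,\xi_1)=j_s(h,\gamma\xi_1)\,w_s(\gamma)\,\frac{\mathcal K_s(\xi_1,\gamma^-)}{\mathcal K_s(\gamma\xi_1,\gamma^-)} .$$
Since $\gamma\xi_1=h^{-1}\xi_1=\gamma^++O(\Lambda_\gamma^{-1})$, we get
$$w_s(h\gamma)\frac{H(\xi_1,\eta_1)}{\mathcal K_s(\xi_1,\eta_1)}=w_s(\gamma)\Big(\frac{H_1(\gamma^+,\gamma^-)}{\mathcal K_s(\gamma^+,\gamma^-)}+O(\Lambda_\gamma^{-\alpha})\Big).$$
A conjugacy class has $O(\ell_\gamma)$ axes in a fixed compact set. By (2.7), the difference of the two sums is therefore holomorphic on $\operatorname{Re}s>-\tau$. Hence $G(H)=G(H_1)$.

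Combining the two cases, $G(H|(h_1,h_2))=G(H)$ whenever both functions lie in $\mathcal A_c$. Any function with sufficiently small support can be moved off the diagonal by some $(h,e)$. This defines $G$ on such functions independently of $h$. A partition of unity gives the extension, which is invariant by construction. ∎

## 4 Invariant functionals contain frequencies of both signs

Let $|\operatorname{Re}s|<\tau$ and $\omega=\operatorname{Im}s$. An **invariant functional** is a linear form $U$ on $C^\beta(\partial)$ that is bounded for the $C^\alpha$ norm and satisfies $U(\varphi|h)=U(\varphi)$ for all $h\in\Gamma$.

Fix $\gamma\ne e$ and write $\Lambda=\Lambda_\gamma$, $w=w_s(\gamma)$. For compactly supported $F$ on $\mathbb R$ put
$$\iota F=\mathcal K_s(\cdot,\gamma^-)\,F\circ x_\gamma,\qquad u(F)=U(\iota F).$$
Invariance under $\gamma$ gives

$$
u\big(F(\Lambda\,\cdot)\big)\underset{(2.3),(3.3)}{=}w\,u(F).\tag{4.1}
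$$

Decompose $F$ into pieces supported where $|x|\asymp\Lambda^n$, and rescale each piece by (4.1). This shows that $u$ is a tempered distribution. The *spectrum* of a Schwartz function is the support of its Fourier transform.

**Proposition 4.1.** *There is $\omega_0$, depending only on $g$ and $\gamma$, with the following property. Let $|\omega|>\omega_0$ and let $U\ne0$ be invariant. Then for each sign there is a Schwartz function $F$ with compact spectrum in $\pm(0,\infty)$ and $u(F)\ne0$.*

The mechanism is the non-integrability (2.4), as in Dolgopyat's method [Do]. We first measure $U$ by a quantity that does not grow with the oscillations of $j_s$.

### 4.1 An invariant norm

For a triple $T=(\xi_0,\xi_1,\eta)$ of distinct points, let $x_T$ be the coordinate on $\partial\setminus\{\eta\}$ with $x_T(\xi_0)=0$, $x_T(\xi_1)=1$ and derivative proportional to $\Omega(\cdot,\eta)$. Put
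$$\Phi_T=\Phi(\cdot,\eta)-\tfrac12\big(\Phi(\xi_0,\eta)+\Phi(\xi_1,\eta)-\Phi(\xi_0,\xi_1)\big),\qquad \iota_TF=|x_T'|^{1/2}e^{s\Phi_T}\,F\circ x_T .$$
By (2.2), $(\iota_{hT}F)|h=\iota_TF$.

Let $\Theta$ be the tent function of height $1$ on $[0,1]$. By cocompactness,
$$N=\sup_T|U(\iota_T\Theta)|<\infty .$$

**Lemma 4.2.** *If $\tau$ is small enough, depending only on $g$, then*
$$|U(\iota_TF)|\le CN\|F\|_{C^\alpha}$$
*for all $T$ and all $F\in C^\beta$ supported in $[0,1]$. The constant is independent of $s$ and $U$.*

*Proof.* Let $J\subset[0,1]$ be a dyadic interval of length $2^{-n}$, and $\Theta_J$ the tent on $J$. Let $T_J$ be the triple formed by the endpoints of $x_T^{-1}(J)$ and by $\eta$. Then
$$\iota_T\Theta_J=2^{-n/2}e^{s(\Phi_T-\Phi_{T_J})}\,\iota_{T_J}\Theta .$$
The difference $\Phi_T-\Phi_{T_J}$ is a constant. For $n=1$ it is a continuous $\Gamma$-invariant function of $T$, so it is bounded by some $C_0$. By iteration it is bounded by $C_0n$ in general.

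The Faber–Schauder expansion $F=\sum_Jc_J\Theta_J$ converges in $C^\alpha$, and $|c_J|\le2^{-n\alpha}\|F\|_{C^\alpha}$. Hence
$$|U(\iota_TF)|\le N\|F\|_{C^\alpha}\sum_{n\ge0}2^{n(\frac12-\alpha)}e^{C_0\tau n}.$$
The series converges if $C_0\tau<(\alpha-\frac12)\log2$. ∎

In particular, $N>0$ when $U\ne0$. When $T$ has third point $\gamma^-$, the maps $\iota$ and $\iota_T$ differ by an affine change of variable and a constant factor whose modulus does not depend on $\omega$. So Lemma 4.2, (4.1) and (2.6) give, uniformly in $\omega$,

$$
|u(F)|\le CN\sup_x\,(1+|x|)^3\big(|F(x)|+|F'(x)|\big).\tag{4.2}
$$

### 4.2 Proof of Proposition 4.1

Suppose that $u$ vanishes on all Schwartz functions with compact spectrum in $(0,\infty)$; the other sign is treated in the same way. We show that $|U(\iota_T\Theta)|\le N/2$ for all $T$ when $|\omega|$ is large. This forces $N=0$, a contradiction. By cocompactness, it suffices to treat $T$ near a given triple $T_0=(\xi_0,\xi_1,\eta)$.

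**Change of base point.** The set $\partial\setminus\big(x_{T_0}^{-1}[0,1]\cup\{\eta\}\big)$ consists of two open arcs. Choose $h\in\Gamma$ such that $\eta'=h\gamma^-$ lies in one of them. Put $\iota'F=(\iota F)|h^{-1}$, so that $U(\iota'F)=u(F)$.

By (3.3), $\iota'F$ is a constant multiple of $\mathcal K_s(\cdot,\eta')\,F\circ x$, where $x=x_\gamma\circ h^{-1}$. Hence
$$\iota_T\Theta=\iota'(\varphi e^{i\omega p}),\qquad p=\big(\Phi_T-\Phi(\cdot,\eta')\big)\circ x^{-1}.$$
The function $\varphi$ is bounded in $C^\beta$ and supported in a fixed compact subset of the interior of a compact interval $J_0$. The function $p$ is bounded in $C^{1+\beta}(J_0)$. These bounds are uniform in $\omega$ and in $T$ near $T_0$.

Conversely, Lemma 4.2 applied to a slightly larger triple gives

$$
|u(Ee^{i\omega p})|\le CN\|E\|_{C^\alpha}\qquad\text{for }E\in C^\beta\text{ supported in }J_0.\tag{4.3}
$$

By (2.4), $|p'|\ge c$ on $J_0$. The function $\Phi(\cdot,\eta)-\Phi(\cdot,\eta')$ tends to $+\infty$ at $\eta$ and to $-\infty$ at $\eta'$. The two choices of arc therefore give opposite signs of $p'$. We choose the arc so that $\omega p'>0$.

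**Approximation by wave packets.** Let $\rho$ be a Schwartz function with integral $1$ and spectrum in $[-1,1]$. Put $\delta=|\omega|^{-12/13}$, $\rho_\delta=\delta^{-1}\rho(\cdot/\delta)$ and
$$F^+(x)=\int\varphi(y)\,e^{i\omega(p(y)+p'(y)(x-y))}\rho_\delta(x-y)\,dy .$$
Since $\delta^{-1}=o(|\omega|)$, the spectrum of $F^+$ is a compact subset of $(0,\infty)$ for large $|\omega|$. Thus $u(F^+)=0$.

Let $\chi$ be a smooth cutoff supported in $J_0$ and equal to $1$ near the support of $\varphi$. Then $(1-\chi)F^+$ tends to $0$ in the Schwartz space. So (4.2) gives $u((1-\chi)F^+)=o(N)$.

Next, $\chi F^+-\varphi e^{i\omega p}=(E_1+E_2)e^{i\omega p}$, where
$$E_1=\chi\,(\varphi*\rho_\delta-\varphi),\qquad E_2(x)=\chi(x)\int\varphi(y)\big(e^{-i\omega R(x,y)}-1\big)\rho_\delta(x-y)\,dy$$
and $R(x,y)=p(x)-p(y)-p'(y)(x-y)$. We have $\|E_1\|_{C^\alpha}\le C\delta^{\beta-\alpha}$.

From $|R|\le C|x-y|^{1+\beta}$ and $|\partial_xR|\le C|x-y|^\beta$ we get
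$$|E_2|\le C|\omega|\delta^{1+\beta},\qquad |E_2'|\le C|\omega|\delta^\beta .$$
Therefore
$$\|E_2\|_{C^\alpha}\le C|\omega|\delta^{1+\beta-\alpha}=C\delta^{\frac23-\alpha}\longrightarrow0 .$$
By (4.3), $U(\iota_T\Theta)=u(\varphi e^{i\omega p}-F^+)=o(N)$ as $|\omega|\to\infty$, uniformly in $U$ and $\operatorname{Re}s$. ∎

### 4.3 Two variables

Let $s$ be a zero of $Z$ with $|\operatorname{Re}s|<\tau$, and let $G$ be given by Proposition 3.2. Use the coordinates $x=x_\gamma(\xi)$ and $z=x_{\gamma^{-1}}(\eta)$. For compactly supported $F\in C^{\alpha_1,\alpha_1}(\mathbb R^2)$ put
$$L_s(F)=G\big(\mathcal K_s(\xi,\gamma^-)\,\mathcal K_s(\gamma^+,\eta)\,F(x,z)\big).$$
This functional satisfies (4.1) in each variable. It is therefore tempered, and

$$
L_s\big(F(\Lambda\,\cdot)\big)=w^2L_s(F).\tag{4.4}
$$

**Corollary 4.3.** *Suppose that $|\operatorname{Im}s|$ exceeds the constants of Proposition 4.1 for $\gamma$ and $\gamma^{-1}$. Then for each open quadrant there is a Schwartz function $F$ with compact spectrum in that quadrant and $L_s(F)\ne0$.*

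*Proof.* By density of sums of products, $U=G(\cdot\otimes\varphi_2)$ is non-zero for some smooth $\varphi_2$. Proposition 4.1 gives $F_1$, with spectrum of the prescribed sign, such that $G(\iota F_1\otimes\varphi_2)\ne0$. This expression is defined by the rescaled decomposition following (4.1).

The same decomposition shows that $\varphi\mapsto G(\iota F_1\otimes\varphi)$ is an invariant functional, and it is non-zero. Applying Proposition 4.1 to it, with $\gamma^{-1}$, gives $F_2$. Take $F=F_1\otimes F_2$. ∎

## 5 Perturbations concentrating on a closed geodesic

We keep $\gamma$ fixed. Let $(q,y)$ be Fermi coordinates along its axis, with $q=t$ on the axis and $y$ the signed distance to it.

A tangent vector $(x,z)$ to $\mathcal G$ at the axis is a Jacobi field
$$Y(x,z,q)=xJ_1(q)+zJ_2(q),$$
where $J_1$ is unstable and $J_2$ is stable. These two fields do not vanish, their Wronskian $W$ is non-zero, and $|J_1/J_2|$ increases from $0$ to $\infty$. Thus $(\varrho,q)\mapsto\varrho\,(J_1(q),J_2(q))$ is a diffeomorphism from $(0,\infty)\times\mathbb R$ onto an open quadrant $Q$.

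Let $F(x,z)=\int\hat F(k)e^{i(k_1x+k_2z)}dk$ with $\hat F\in C_c^\infty(Q)$. Put
$$\mathsf f(q,y)=-\frac{2|W|}{a_2(q)}\int_0^\infty\hat F\big(\varrho J_1(q),\varrho J_2(q)\big)\,e^{i\varrho y}\,\frac{d\varrho}{\varrho},$$
where $a_2$ is evaluated along the axis. The change of variables above gives

$$
F(x,z)=\int\tfrac12a_2(q)\,(\partial_y^2\mathsf f)\big(q,Y(x,z,q)\big)\,dq.\tag{5.1}
$$

The function $\mathsf f$ is compactly supported in $q$ and Schwartz in $y$. It has Schwartz antiderivatives in $y$ of every order. With a fixed cutoff $\chi$ equal to $1$ near $0$, define

$$
f_n(q,y)=\chi(y)\,\mathsf f(q,\Lambda^ny).\tag{5.2}
$$

These complex-valued functions are uniformly bounded and supported in a fixed compact set.

**Proposition 5.1 (Response to $f_n$).** *Let $s$ be a zero of $Z$ with $|\operatorname{Re}s|<\tau$, with leading polar part $\mathcal T$. As $n\to\infty$,*

$$
\mathcal T\Big(\mathcal I\big(sf_n+\tfrac12\mathcal Df_n\big)\Big)=\Lambda^ne^{-2ns\ell_\gamma}\Big(\frac{2L_s(F)}{\mathcal K_s(\gamma^+,\gamma^-)}+o(1)\Big).\tag{5.3}
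$$

We first show that geodesics which are not tangent to the axis contribute very little.

**Lemma 5.2.** *Let $A,\mathsf q,\mathsf y$ be functions of $(x,z,t)$ in a bounded set of $\alpha_1$-regular functions, with $\mathsf q,\mathsf y$ real. Suppose that $A$ is supported in a fixed compact set, and that $|\mathsf y|+|\partial_t\mathsf y|\ge c$ on its support. If $\mathsf g$ is any derivative of $\mathsf f$, then for all $N$ and all $\mu\ge1$,*
$$\Big\|\int A\,\mathsf g(\mathsf q,\mu\mathsf y)\,dt\Big\|_{C^{\alpha_1,\alpha_1}}\le C_N\mu^{-N}.$$

*Proof.* Split the integral with a smooth cutoff in $\mathsf y$. Where $|\mathsf y|\ge c/4$, use the rapid decay of $\mathsf g$.

Where $|\mathsf y|\le c/2$, we have $|\partial_t\mathsf y|\ge c/2$. Write $\mathsf g=\partial_y\mathsf g_1$ with $\mathsf g_1$ of the same type, so that
$$\mathsf g(\mathsf q,\mu\mathsf y)=\frac{1}{\mu\,\partial_t\mathsf y}\Big(\partial_t\big[\mathsf g_1(\mathsf q,\mu\mathsf y)\big]-\partial_t\mathsf q\;(\partial_q\mathsf g_1)(\mathsf q,\mu\mathsf y)\Big).$$
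Each integration by parts gains a factor $\mu^{-1}$ and keeps the coefficients $\alpha_1$-regular. The composition that remains at the end has norm $O(\mu^2)$. ∎

*Proof of Proposition 5.1.* Put $H_n=\Lambda^{-2n}\mathcal I(sf_n+\frac12\mathcal Df_n)$. Since $(\Lambda w)^{2n}=\Lambda^ne^{-2ns\ell_\gamma}$, we have to find the limit of $w^{-2n}\mathcal T(H_n)$.

By (2.5), $H_n$ is a finite sum of terms

$$
\Lambda^{-jn}\int A\,\mathsf g(q,\Lambda^ny)\,dt,\qquad j\in\{0,1,2\}.\tag{5.4}
$$

Here $A$ is $\alpha_1$-regular with compact support, and $\mathsf g$ is a derivative of $\mathsf f$. Because $|\nabla y|=1$, the only term with $j=0$ has integrand $\frac12a_2\chi\,(\partial_y^2\mathsf f)(q,\Lambda^ny)$.

**Away from the axis.** The equations $y=\partial_ty=0$ hold only on the axis, with its two orientations. Outside fixed neighbourhoods of these two points of $\mathcal G$, Lemma 5.2 shows that $H_n=O(\Lambda^{-Nn})$ in $\mathcal A$ for every $N$. By (2.6), this part is negligible.

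The two neighbourhoods contribute equally, since $H_n$ and $\mathcal T$ are symmetric in $\xi$ and $\eta$.

**Near the axis.** Let $\psi_0(x,z)$ be a cutoff with small support, equal to $1$ near $0$. Put $\psi_1=\psi_0-\psi_0(\Lambda\,\cdot)$. By the definitions of $G$ and $L_s$,
$$\mathcal T(\psi_0H_n)=L_s(\psi_0\kappa H_n),\qquad \kappa=\frac{\mathcal K_s(\xi,\eta)}{\mathcal K_s(\xi,\gamma^-)\,\mathcal K_s(\gamma^+,\eta)},\qquad\kappa(0)=\frac1{\mathcal K_s(\gamma^+,\gamma^-)} .$$
Since $\psi_0=\psi_0(\Lambda^n\cdot)+\sum_{k=1}^n\psi_1(\Lambda^{n-k}\cdot)$, we get

$$
w^{-2n}\mathcal T(\psi_0H_n)\underset{(4.4)}{=}L_s\big(\psi_0\,(\kappa H_n)(\Lambda^{-n}\cdot)\big)+\sum_{k=1}^nw^{-2k}L_s\big(\psi_1\,(\kappa H_n)(\Lambda^{k-n}\cdot)\big).\tag{5.5}
$$

Put $m=n-k$. After dilating $(x,z)$ by $\Lambda^{-m}$, the integral in (5.4) becomes $\int A_m\,\mathsf g(\mathsf q_m,\Lambda^k\mathsf y_m)\,dt$, where
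$$A_m=A(\Lambda^{-m}\cdot,t),\qquad\mathsf q_m=q(\Lambda^{-m}\cdot,t),\qquad\mathsf y_m=\Lambda^m\,y(\Lambda^{-m}\cdot,t).$$
The function $y$ and all its $t$-derivatives are $C^{1+\beta}$ in $(x,z)$ and vanish at $(x,z)=0$. The three families are therefore bounded sets of $\alpha_1$-regular functions. As $m\to\infty$ they converge uniformly to $A(0,t)$, $t$ and $Y$ respectively.

The map $(x,z)\mapsto(y,\partial_ty)$ has invertible differential at $0$. Hence $|\mathsf y_m|+|\partial_t\mathsf y_m|\ge c$ on the support of $\psi_1$, uniformly in $m$.

By Lemma 5.2 and (2.6), the $k$-th term of (5.5) is $O(\Lambda^{-k})$, uniformly in $n$. For fixed $k\ge0$, formula (5.1) shows that $(\kappa H_n)(\Lambda^{k-n}\cdot)$ converges uniformly to $\kappa(0)F(\Lambda^k\cdot)$ on the relevant support. It is bounded in $C^{\alpha_1,\alpha_1}$, so it converges in $C^{\alpha,\alpha}$.

By dominated convergence and (4.4), the limit of (5.5) is
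$$\kappa(0)\Big(L_s(\psi_0F)+\sum_{k\ge1}L_s\big(\psi_1(\Lambda^{-k}\cdot)F\big)\Big)=\kappa(0)L_s(F).$$
Adding the opposite orientation gives (5.3). ∎

## 6 Proof of Theorem 1.5 (independent motion of the zeros)

### 6.1 The residual set

A relatively closed subset of an open set has nowhere dense boundary. We list countably many such subsets of the Baire space $\mathcal M$, and let $\mathcal M_0$ be the complement of all their boundaries. Thus **any listed condition that holds at $g\in\mathcal M_0$ holds in a neighbourhood of $g$**.

**(a) Bounds.** Let $R\subset\mathbb C$ be an open rectangle with rational vertices, and let $N\in\mathbb N$. Consider the open set of metrics for which $R$ meets $\{\operatorname{Re}s>h_{\rm top}(g)\}$, where $h_{\rm top}$ is the topological entropy. In this set we list the condition: $Z_g$ is holomorphic on $R$ and $|Z_g|\le N$ there. It is closed by Montel's theorem.

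On its interior, $Z_g$ depends continuously on $g$ by Vitali's theorem. It is also $C^1$ along smooth finite-dimensional families, by Lemma B.1.

**(b) Non-splitting.** Let $D$ be a rational disc with closure in $R$. Inside the interior just described, consider the open set where $Z_g$ has no zero on $\partial D$ and at least one zero in $D$. We list the condition: $Z_g$ has only one distinct zero in $D$. It is closed by Rouché's theorem.

On its interior, this zero $s(g)$ has locally constant multiplicity $m$, and
$$s(g)=\frac1{2\pi i\,m}\oint_{\partial D}\zeta\,\frac{Z_g'(\zeta)}{Z_g(\zeta)}\,d\zeta .$$
So $s(g)$ is continuous, and $C^1$ along smooth families. We call these countably many functions **branches**.

**(c) Relations.** On the common domain of finitely many branches we list the following closed conditions:

- $e^{2(s_1-s_2)\ell_\gamma}=1$, for each $\gamma\ne e$;
- the vanishing of a given integer polynomial in these branches, finitely many lengths and finitely many Laplace eigenvalues.

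Fix $g\in\mathcal M_0$. By Proposition 3.1, (a) and (b), every zero with $|\operatorname{Re}s|<\tau$ lies on a branch. We extend its derivative $ds$ complex-linearly to $C^\infty(M;\mathbb C)$.

### 6.2 Asymptotics of the derivative

Choose $\gamma_1,\gamma_2\in\Gamma\setminus\{e\}$ whose closed geodesics have different images in $M$. Let $\omega_0$ be the largest of the constants of Proposition 4.1 for $\gamma_1^{\pm1}$ and $\gamma_2^{\pm1}$. This defines $\mathcal B$.

**Lemma 6.1.** *Let $\gamma\in\{\gamma_1,\gamma_2\}$ and let $s\in\mathcal B$ be a zero. For every $F$ as in Section 5, the functions (5.2) satisfy*

$$
ds\big(\overline{f_n}\big)=\Lambda_\gamma^ne^{-2ns\ell_\gamma}\big(C_s(F)+o(1)\big).\tag{6.1}
$$

*The constant $C_s(F)$ is non-zero for some $F$.*

*Proof.* Since the zero does not split, $\dot Z/Z$ has at most a simple pole at $s$. Its residue is $-m\,ds(\overline f)$, where $m$ is the multiplicity.

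If $\nu\ge2$, then (3.2) gives $\mathcal T(\mathcal I(sf+\frac12\mathcal Df))=0$ for all $f$. This contradicts Proposition 5.1 and Corollary 4.3. So $\nu=1$, and
$$-m\,ds(\overline f)=\mathcal T\Big(\mathcal I\big(sf+\tfrac12\mathcal Df\big)\Big).$$
The same two results now give the lemma. ∎

### 6.3 Conclusion

**The non-resonant case.** Assume (1.2). Suppose also that, for one $\gamma\in\{\gamma_1,\gamma_2\}$, the numbers $e^{-2s_j\ell_\gamma}$ are distinct. We show that all $c_j$ vanish.

Otherwise, discard the vanishing coefficients and order the rest so that $\operatorname{Re}s_1$ is minimal. Choose $F$ with $C_{s_1}(F)\ne0$.

The functions $\overline{f_n}$ are uniformly bounded, while $|\Lambda_\gamma^ne^{-2ns_1\ell_\gamma}|\to\infty$ by (2.6). So (1.2) and (6.1) give
$$\sum_jc_j\,C_{s_j}(F)\,e^{-2n(s_j-s_1)\ell_\gamma}\longrightarrow0 .$$
For $j\ne1$, the number $e^{-2(s_j-s_1)\ell_\gamma}$ has modulus at most $1$ and differs from $1$. Averaging over $n$ gives $c_1C_{s_1}(F)=0$, a contradiction.

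**Resonances do not occur.** Suppose that distinct zeros $s,s'\in\mathcal B$ satisfy $e^{2(s-s')\ell_{\gamma_1}}=1$. By (c), the non-zero quantity $(s-s')\ell_{\gamma_1}$ is constant near $g$. By (2.5), $ds-ds'$ then satisfies (1.2).

The non-resonant case, applied with $\gamma_2$, forces $e^{2(s-s')\ell_{\gamma_2}}=1$. By (c) again, $\ell_{\gamma_1}/\ell_{\gamma_2}$ is constant near $g$. This is false: take $f\ge0$ vanishing on one of the two geodesics but not on the other.

So the non-resonant case always applies with $\gamma_1$, and (1.2) implies that all $c_j$ vanish.

**Surjectivity.** Suppose that the map in the last assertion is not onto. Then $\operatorname{Re}\sum_jc_j\,ds_j(f)=0$ for all real $f$, with the $c_j$ not all zero. This is a non-trivial linear relation between the derivatives of the $2k$ distinct zeros $s_j,\bar s_j$, which we have just excluded. ∎

## 7 Proof of Theorems 1.6 and 1.3 (algebraic independence and failure of the Riemann hypothesis)

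*Proof of Theorem 1.6.* Suppose that $P(s_1,\dots,s_k)=0$ for distinct zeros in $\mathcal B$, where $P$ is a non-zero polynomial over the field in the statement. Take $P$ of minimal total degree. After clearing denominators, its coefficients are integer polynomials in lengths and eigenvalues. By (c), the relation persists near $g$.

Along $e^{2\varepsilon f}g$, each length changes by $O(|\varepsilon|\sup|f|)$. By the min-max principle, so does each eigenvalue. Dividing the relation by $\varepsilon$ and letting $\varepsilon\to0$ gives (1.2) with $c_j=\partial_jP(s_1,\dots,s_k)$.

By Theorem 1.5, all these numbers vanish. But $P$ is not constant, so some $\partial_jP$ is a non-zero polynomial of smaller degree. This contradicts minimality. ∎

*Proof of Theorem 1.3.* Suppose that $s$ and $-s$ are both zeros. One of them has non-negative real part. By Theorem 1.1 and discreteness of the zeros, both lie in $\mathcal B$, apart from finitely many exceptional pairs. For a pair in $\mathcal B$, the relation $s+(-s)=0$ contradicts Theorem 1.6.

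Finally, the zeros are invariant under complex conjugation. A zero on the imaginary axis satisfies $-s=\bar s$, so it is a common zero of $Z_g(s)$ and $Z_g(-s)$. ∎

## Appendix A. Proof of Proposition 3.1

We use two classical results.

**Coding** [Ra, Bo]. The geodesic flow has a Markov family of rectangles contained in smooth transversal discs. It gives a transitive subshift of finite type $(\Sigma,\sigma)$. In dimension three the rectangles can be bounded by finitely many weak stable and unstable leaves. Each such leaf contains at most one closed orbit, so the coding is a period-preserving bijection on primitive closed orbits, with finitely many exceptions.

**Symbolic determinants** [Po, Ha1], see also [PP, Chapter 10]. Let $\varphi$ be a complex function on a transitive one-sided subshift of finite type. Suppose that its oscillation on $n$-cylinders is $O(\theta^n)$, with $\theta<1$. Write $S_n$ for Birkhoff sums and $\Pr$ for pressure. Then
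$$d(\zeta,\varphi)=\exp\Big(-\sum_{n\ge1}\frac{\zeta^n}{n}\sum_{\sigma^nx=x}e^{S_n\varphi(x)}\Big)$$
is holomorphic for $|\zeta|<\theta^{-1}e^{-\Pr(\operatorname{Re}\varphi)}$.

The usual passage to one-sided functions halves the Hölder exponent. We use the mixed differences to avoid this loss.

**Step 1: one-sided functions.** Given $H\in\mathcal A_c$, put $F_H=\overline{H\chi}$, where $\chi\in C_c^\infty(\mathbb R_t)$ has integral $1$. For $F\in\{1,r^u,F_H\}$, let $F^\#(x)$ be the integral of $F$ up to the first return. Put $\psi=(r^u)^\#$, so that $\Pr(-\psi)=0$.

Fix a lift of each rectangle. Then $\xi$ depends only on $(x_i)_{i\ge0}$, and $\eta$ only on $(x_i)_{i\le0}$. On each cylinder $[x_0x_1]$, the function $F^\#$ is a $C^{\alpha,\alpha}$ function of $(\xi,\eta)$.

Agreement of the symbols $x_0,\dots,x_n$ determines $\xi$ up to $Ce^{-S_n\psi(x)}$. By (2.1), agreement of $x_{-n},\dots,x_0$ determines $\eta$ up to $Ce^{-S_n\psi(\sigma^{-n}x)}$.

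Let $\varpi$ replace the past of $x$ by a fixed past depending only on $x_0$. Then $F^\#$ is cohomologous to the one-sided function
$$\tilde F(x)=F^\#(\varpi x)+\sum_{n\ge0}\big(F^\#(\sigma^{n+1}\varpi x)-F^\#(\sigma^n\varpi\sigma x)\big).$$

Suppose that $x$ and $x'$ agree in positions $0,\dots,N$. For $n\le N-2$, the difference of their $n$-th terms is a mixed difference. The corresponding rectangle has sides $O(e^{-S_n\psi})$ and $O(e^{-(S_N-S_n)\psi})$, so this difference is $O(e^{-\alpha S_N\psi})$. For larger $n$, each term is itself $O(e^{-\alpha S_n\psi})$. Hence

$$
|\tilde F(x)-\tilde F(x')|\le C(N+1)\,e^{-\alpha S_N\psi(x)}.\tag{A.1}
$$

**Step 2: a uniform contraction rate.** Choose $\alpha'$ with $\frac12+\tau/\min r^u<\alpha'<\alpha$. Let $\psi_0>0$ be a one-sided function cohomologous to $\psi$, for instance a long Birkhoff average of $\widetilde{r^u}$.

There are $\epsilon>0$ and a locally constant positive integer-valued function $n$ with
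$$\alpha'\psi_0<\epsilon n<\alpha\psi_0 .$$
After recoding, $n$ depends only on $x_0$. Replace each symbol $a$ by a chain of $n(a)$ symbols, and extend all functions by zero on the added symbols. Sums over periodic orbits are unchanged.

By (A.1), our functions now have oscillation $O(\theta^N)$ on $N$-cylinders, with $\theta=e^{-\epsilon}$. The condition $\theta e^{\Pr(\operatorname{Re}\varphi)}<1$ on the new shift is equivalent to $\Pr(\operatorname{Re}\varphi-\epsilon n)<0$ on the old one.

This condition holds for $\varphi_s=-s\tilde1-\frac12\widetilde{r^u}$ whenever $\operatorname{Re}s>-\tau$. Indeed, up to coboundaries,
$$\operatorname{Re}\varphi_s-\epsilon n\le-\Big(\frac12+\alpha'-\frac{\tau}{\min r^u}\Big)\psi ,$$
and the bracket exceeds $1$.

**Step 3: conclusion.** The Taylor coefficients $d_k(s,v)$ of $d(\zeta,\varphi_s+v\tilde F_H)$ are entire in $(s,v)$, and locally bounded by $C^k$. For $\operatorname{Re}s>-\tau$ and small $v$, the result quoted above bounds $\limsup|d_k|^{1/k}$ by a continuous function smaller than $1$. By Hartogs' lemma, $d(1,\varphi_s+v\tilde F_H)$ is holomorphic in $(s,v)$ there.

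By (1.1), $Z(s)$ is the product of $d(1,\varphi_s)$, the factors with $k\ge1$, and finitely many factors correcting the coding. The last two contributions are holomorphic and non-vanishing on $\operatorname{Re}s>-\tau$. By (3.1),
$$\Xi_s(H)=-\partial_v\log d(1,\varphi_s+v\tilde F_H)\big|_{v=0}+\text{holomorphic}.$$
This proves both holomorphy statements.

Finally, restrict to functions $H$ supported in a fixed compact set. The linear map $H\mapsto Z\,\Xi(H)$ into holomorphic functions on $\operatorname{Re}s>-\tau$ has closed graph, because it is continuous for $\operatorname{Re}s$ large. The closed graph theorem gives the bound. ∎

## Appendix B. Dependence on the metric

**Lemma B.1.** *Let $g_\varepsilon$ be a smooth family in $\mathcal M$, with $\varepsilon$ near $0$ in $\mathbb R^d$. Let $R\subset\mathbb C$ be an open rectangle meeting $\{\operatorname{Re}s>h_{\rm top}(g_0)\}$. Suppose that the functions $Z_{g_\varepsilon}$ are holomorphic and uniformly bounded on $R$. Then they are $C^1$ in $\varepsilon$ near $0$, locally uniformly on $R$.*

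*Proof.* We use smooth structural stability [LMM, Appendix A]. It provides orbit equivalences $h_\varepsilon$ and continuous functions $v_\varepsilon$ with $Dh_\varepsilon X=v_\varepsilon\,X_\varepsilon\circ h_\varepsilon$. Both are $C^\infty$ in $\varepsilon$ for the $C^0$ topology.

The function $r_\varepsilon=r^u_\varepsilon\circ h_\varepsilon$ solves
$$Xr_\varepsilon+v_\varepsilon\big(r_\varepsilon^2+K_\varepsilon\circ h_\varepsilon\big)=0 .$$
The linearized operator $X+2r^u$ is invertible from $\{r\in C^0:Xr\in C^0\}$ to $C^0$. By the implicit function theorem, $r_\varepsilon$ is also $C^\infty$ in $\varepsilon$.

The perturbed values of $\ell_\gamma$ and $\log\Lambda_\gamma$ are $\int_\gamma v_\varepsilon$ and $\int_\gamma v_\varepsilon r_\varepsilon$. Their derivatives of order $k$ are therefore $O_k(\ell_\gamma)$. So $Z_{g_\varepsilon}$ is $C^\infty$ in $\varepsilon$ on a small disc in $R\cap\{\operatorname{Re}s>h_{\rm top}(g_0)\}$.

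Consider the $k$-th finite difference of $Z_{g_\varepsilon}$ in $\varepsilon$, with step $\delta$. It is $O(|\delta|^k)$ on that disc and $O(1)$ on $R$. By the two-constants theorem it is $O(|\delta|^{k\vartheta})$ on a given compact subset of $R$, where $0<\vartheta<1$ does not depend on $k$.

Take $k$ with $k\vartheta>1$. The finite-difference characterization of Hölder–Zygmund spaces then gives $C^1$ regularity. ∎
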